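\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\Zpbar}{\overline{\Z}_p}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
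\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\length}{length}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{situation}[thm]{Situation}
\numberwithin{equation}{subsection}

\begin{document}
\title[A finite criterion for modularity]{A finite criterion for the
modularity of $p$-adic Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that modularity can be recognised from finitely many Frobenius
traces, each known to finite precision. More precisely, for a fixed prime
$p$ and level $N$ there is an exponent $A$ with the following property.
Take a point modulo $p^n$ of the big Hecke algebra of $\GL_2/\Q$, of
integral weight between $1$ and $Y$, where $n\ge Y^A$. If its eigenvalues at
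the primes up to $Y^A$ are congruent to algebraic numbers whose joint degree
and logarithmic height are at most $Y$, then it is the reduction of a Tate
twist of a classical newform. Nothing is assumed at $p$, and no lift to
characteristic zero is given. The proof combines a transcendence argument
with a rigidity theorem for a single Hecke operator. In particular, the
Ramanujan and Sato--Tate conjectures for a pro-modular representation can be
deduced from polynomially many of its traces.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{}
The purpose of this paper is to prove a modularity theorem whose hypotheses
involve only a finite amount of information about Frobenius elements. Fix a
prime $p$ and a level $N$, and let $\T$ be the big $p$-adic Hecke algebra.
Let $x$ be a point of $\T$ modulo $p^n$, with determinant
$\chi\epsilon^{w-1}$, where $\chi$ is a Dirichlet character modulo $N$ and
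$1\le w\le Y$. Suppose that the eigenvalues $x(T_l)$ for $l\le Y^A$ are
congruent to algebraic numbers $a_l$ which generate a field of degree at
most $Y$, and which have a common denominator and conjugates of size at most
$e^Y$. We prove that if $n\ge Y^A$, then $x$ is the reduction of a Tate twist
of a newform, and that the $a_l$ are exactly the eigenvalues of this twist
(Theorem \ref{thm:main}). The exponent $A$ depends only on $N$ and $p$. Thus
all sufficiently good algebraic approximations to the $p$-adic space of
eigenforms are modular forms.

The known proofs of the Sato--Tate conjecture, such as those of \cite{BLGHT}
and \cite{BLGG}, rest on automorphy lifting theorems, and the delicate
hypotheses of these theorems are the ones at $p$. Indeed a large part of
\cite{BLGG} is devoted to placing two representations on one component of a
crystalline lifting ring. The work on the Fontaine--Mazur conjecture for
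$\GL_2$ (\cite{Kis}, \cite{Em}, \cite{Pan1}, and recently \cite{Tho}) has
weakened these hypotheses greatly, but it starts from a de Rham
representation. Serre had earlier asked whether the rationality of the
Frobenius polynomials is by itself enough to make a representation part of a
compatible system \cite[Chapter I]{Ser}. For abelian representations this is
true, by transcendence theory (\cite{Ser}, \cite{Hen}). On the other hand,
there are infinitely ramified representations with rational and pure
Frobenius polynomials \cite{KLR}. The familiar finite criteria, those of
Sturm and of Faltings--Serre, are of a different kind: they compare two
objects which are both already known to exist.

Our theorem needs no candidate newform and no condition at $p$. It applies
to points modulo $p^n$ which are not known to lift, and the coefficient field
may grow with $Y$. The hypothesis that we keep is that $x$ is a point of
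$\T$. For representations in characteristic zero this is usually automatic.
By \cite[Theorem 1.2.3]{Em}, which builds on \cite{Bo} (see also \cite{All}),
a continuous, odd, finitely ramified $\rho:G_\Q\to\GL_2(\Qpbar)$ is
pro-modular of some level if $p>2$, the restriction of $\bar\rho$ to
$G_{\Q(\zeta_p)}$ is irreducible, and the semisimplification of
$\bar\rho|_{G_{\Q_p}}$ is not a twist of $1\oplus1$ or of
$1\oplus\bar\epsilon$.

Here is how the proof goes. We first show that $\T$ is approximated very
efficiently by classical points. Modulo the $n$-th power of its radical, it
is seen by the derivatives of modular forms of total weight $O(n(\log n)^2)$.
The reason is arithmetic. Every component of $\T$ contains many classical
points, and their eigenvalues are algebraic integers of controlled size, so
the points cannot all be $p$-adically close to a hypersurface of low degree.
This is a determinant argument in the style of \cite{BP}. Comparisons of
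weight with nilpotence in characteristic $p$ go back to \cite{NS} and
\cite{Med}.

It follows that the series $F=\sum x(T_m)q^m$ behaves $p$-adically almost
like an analytic function of $E_2$, $E_4$ and $E_6$. The pigeonhole principle
then gives a polynomial $P$ with small coefficients for which
$P(E_2,E_4,E_6,F)$ is divisible by a large power of $p$. Since the first
coefficients of $F$ are small algebraic numbers, the first coefficients of
this series vanish. So $F$ is $q$-adically very close to a series $\alpha$
which is algebraic over the quasimodular forms. Auxiliary polynomials in
$E_2,E_4,E_6$ are familiar from the work of Nesterenko \cite{Nes}, and we use
his multiplicity estimate.

With finite data we know little about $\alpha$. We do not know that it
converges on the upper half plane, and we can transfer only boundedly many
Hecke relations from $F$ to $\alpha$. The last ingredient is that one
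relation is enough: an algebraic series of integral weight which is an
eigenfunction of a single Hecke operator is a quasimodular form of congruence
level. To see this we show that the Galois closure of $\alpha$, if it were
nontrivial, would contain a nontrivial extension stable under a contraction
of the upper half plane. Such an extension is unramified. Dwork's trick of
enlarging a radius of convergence shows that it is generated by a modular
function with bounded denominators, and the theorem of
Calegari--Dimitrov--Tang \cite{CDT} finishes the argument. The use of Hecke
operators against noncongruence forms goes back to Serre, Thompson and
Berger, and also plays a part in \cite{CDT}.

The result falls short of what one would most like to have, in two ways. We
treat only $\GL_2$ over $\Q$, and we do not make $A$ explicit. The argument
depends on the fact that Hecke eigenvalues are the coefficients of series
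which can be multiplied together. We know of no substitute for this in higher
rank, where a theorem of this kind would bear on the Sato--Tate conjecture
for general abelian varieties.

Section \ref{sec:notation} fixes conventions, and section \ref{sec:zero}
collects the zero estimates that we need. The approximation theorem for $\T$
is proved in section \ref{sec:approx}, and the auxiliary polynomial is
constructed in section \ref{sec:poly}. Section \ref{sec:rigid}, which does
not depend on sections \ref{sec:approx} and \ref{sec:poly}, contains the
rigidity theorem. The main theorem and its consequences are in section
\ref{sec:main}.

\section{Notation}\label{sec:notation}
We fix a prime $p$ and an integer $N$ divisible by $p$, whose prime-to-$p$
part $M$ is at least $4$. The letters $C$ and $c$ denote positive constants
depending only on $N$ and $p$, which may change from line to line. Outside
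sections \ref{sec:zero} and \ref{sec:rigid}, the letter $l$ denotes a prime
not dividing $N$. We fix $\Qbar\subset\Qpbar\cong\C$, and normalise the
valuation $v$ of $\Qpbar$ by $v(p)=1$. We write $G_N$ for the Galois group of
the maximal extension of $\Q$ unramified outside $N\infty$, $\Frob_l$ for an
arithmetic Frobenius, and $\epsilon$ for the $p$-adic cyclotomic character.

A finite set of algebraic numbers has \emph{complexity at most $Y$} if it
generates a field of degree at most $Y$, and there is a positive integer
$b\le e^Y$, prime to $p$, such that for each $a$ in the set $ba$ is an
algebraic integer with all conjugates of absolute value at most $e^Y$.

Put $q=e^{2\pi iz}$ and $\theta=q\,d/dq$, and let $U_l$ and $V_l$ be the usual
operators on $q$-series. The word \emph{newform} covers both the normalised
cuspidal newforms and the normalised Eisenstein series attached to pairs of
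primitive characters, including $-E_2/24$. If $f$ is a newform of weight
$\kappa\ge1$ and character $\chi_f$, we put $d_l(f)=\chi_f(l)l^{\kappa-1}$,
which is $0$ when $l$ divides the level. The Euler factor of $f$ at $l$ is
then $(1-a_l(f)t+d_l(f)t^2)^{-1}$.

A \emph{quasimodular form} of weight $i$ on a congruence subgroup is a sum
$\sum_j\phi_jE_2^j$, with $\phi_j$ a holomorphic modular form of weight
$i-2j$ on that subgroup \cite{KZ}. The $\phi_j$ are uniquely determined. For
$i\ge1$, the quasimodular forms of weight $i$ on $\Gamma_1(L)$ are spanned by
the series $\theta^jf(q^e)$, where $j\ge0$, $f$ is a newform of weight $i-2j$,
and $e$ times the level of $f$ divides $L$. We write $R=\C[E_2,E_4,E_6]$, and
$R_{\le s}$ for the span of its elements of weight at most $s$. The group
$\SL_2(\Z)$ acts on the graded ring of all quasimodular forms by acting on
the $\phi_j$ and fixing $E_2$. Its invariants are $R$.

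Finally, $\cP=\bigcup_e\C((q^{1/e}))$ is the algebraically closed field of
Puiseux series, with its valuation $\ord$. An affine map $u(z)=rz+b$, with
$r\in\Q_{>0}$ and $b\in\Q$, acts on $\cP$ by the automorphism
$\phi\mapsto\phi\circ u$ which sends $q^\nu$ to $e^{2\pi i\nu b}q^{r\nu}$.

\section{Orders of vanishing}\label{sec:zero}
\subsection{}
Nesterenko's multiplicity estimate \cite[Theorem 3]{Nes} implies that a
nonzero element of $R_{\le s}$ has order at most $Cs^3$. We need two
consequences.

\begin{lem}\label{lem:zero}
Let $\Phi$ be a sum of quasimodular forms on $\Gamma(L)$ of distinct weights
at most $s$, not all zero. Then $\ord\Phi\le C(L^3s)^3$.
\end{lem}
\begin{proof}
The product of the conjugates of $\Phi$ under $\SL_2(\Z/L\Z)$ is a nonzero
element of $R_{\le L^3s}$, and each factor has nonnegative order.
\end{proof}

Say that $\gamma\in\cP$ has \emph{size at most $s$} if it is a root of a
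nonzero polynomial of degree at most $s$ with coefficients in $R_{\le s}$.

\begin{lem}\label{lem:size}
Suppose that $\gamma$ and $\gamma'$ have size at most $s$.
\begin{enumerate}
\item If $\gamma\ne0$, then $\ord\gamma\le Cs^3$.
\item Every $\C$-linear combination of $\gamma$ and $\gamma'$ has size at
most $2s^2$.
\item For $b\in\Z$ and $l$ prime, the series $\gamma(z+b)$, $\gamma(lz)$ and
$\gamma((z+b)/l)$ have size at most $l^3s$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), we may assume that $\ord\gamma>0$ and that the polynomial has nonzero
constant term. This term then has order at least $\ord\gamma$. For (2), take
a resultant. For (3), the substitution turns the coefficients of the
polynomial into sums of quasimodular forms on $\Gamma(l)$ of weight at most
$s$, and we take the product of the conjugate polynomials.
\end{proof}

\section{An approximation theorem for the Hecke algebra}\label{sec:approx}
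\subsection{Completed homology}
Let $\Gamma=\Gamma_1(M)$, a free group of some rank $r$. Put $G=\GL_2(\Z_p)$,
let $G_s$ be its principal congruence subgroup of level $p^s$, and put
$\Lambda=\Z_p[[G]]$. For a $\Z_p[G]$-module $W$, the group $H_1(\Gamma,W)$ is
the kernel of a map $W^r\to W$. The ring $\h=\Z_p[T_l,D_l:l\nmid N]$ acts on
it, functorially in $W$, through the usual double cosets of integral
matrices. Here $D_l$ is normalised to act on a newform $f$ by $d_l(f)$. For
$(m,N)=1$ we define $T_m\in\h$ by
\[\sum T_mm^{-s}=\prod_l(1-T_ll^{-s}+D_ll^{-2s})^{-1}.\]

The completed homology $\widetilde H=H_1(\Gamma,\Lambda)\subset\Lambda^r$ is a
right $\Lambda$-module, and $\T$ is the closure of the image of $\h$ in
$\End_\Lambda(\widetilde H)$. This is the usual big Hecke algebra of tame level
$M$. We recall (see \cite{Em}, \cite{Che}) that $\T$ is reduced, that it is a
finite product of complete Noetherian local rings with finite residue fields,
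and that it carries a continuous two-dimensional determinant of $G_N$ for
which $\Frob_l$ has characteristic polynomial $t^2-T_lt+D_l$. Let $\m$ be its
Jacobson radical. Since $\T/\m^2$ is finite, $\T$ is topologically generated
by the $T_l$ and $D_l$ with $l\le C$. A representation of $G_N$ is
\emph{pro-modular of level $N$} if its determinant in this sense comes from a
$\Qpbar$-point of $\T$.

Let $P_k$ be the module of $\Z_p$-valued functions on $G$ which, on each coset
of $G_1$, are polynomials of degree at most $k$ in the matrix entries, with
coefficients in $\Q_p$. Its dual $W_k$ is a quotient ring of $\Lambda$, and as a
left $G$-module
\[W_k[1/p]\cong\Q_p[G/G_1]\otimes\bigoplus_{a+2j\le k}
(\Sym^a\otimes{\det}^j)^{\oplus(a+1)}.\]
For a newform $f$ and $j\ge0$, let $x_{f,j}$ be the system of eigenvalues
$T_l\mapsto l^ja_l(f)$, $D_l\mapsto l^{2j}d_l(f)$. Let $\cX_k$ be the set of the
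$x_{f,j}$ for which $f$ has level dividing $Mp^2$ and weight $\kappa\ge2$, and
$\kappa+2j\le k+2$. This set is stable under $\Gal(\Qbar/\Q)$. It has at most
$Ck^3$ elements, of which at most $Ck^2$ come from Eisenstein series or CM
forms. By the Eichler--Shimura isomorphism, $\h$ acts semisimply on
$H_1(\Gamma,W_k)\otimes\Qpbar$, through elements of $\cX_k$, each with
multiplicity at most $Ck$.

Let $H_k$ be the image of $\widetilde H$ in $H_1(\Gamma,W_k)$, and let
$I_k\subset\T$ be its annihilator. Then $\T/I_k$ is reduced and finite free over
$\Z_p$, and its $\Qpbar$-points belong to $\cX_k$. For $x=x_{f,j}\in\cX_k$, the
series
\[F_x=\sum_{(m,N)=1}x(T_m)q^m\]
is a quasimodular form of weight $\kappa+2j$ on $\Gamma_1(N^4)$.

\subsection{Classical points on a component}
The first lemma is a variant of a result of Harris \cite{Har}.

\begin{lem}\label{lem:rank}
If $0\ne\lambda\in\Lambda$, then the rank of $\lambda W_k$ is
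$\gg_\lambda k^4$ for large $k$.
\end{lem}
\begin{proof}
We may assume that $\lambda$ has nonzero image in $\F_p[G/G_s]$ for some
$s\ge1$. We bound from below the rank of the transposed operator on $P_k/p$,
which is a space of $\F_p$-valued functions on $G$.

On a coset of $G_s$ we use the coordinate $y=(g-g_0)/p^s$, where $g_0$ is the
representative with entries in $[0,p^s)$. Let $Q_n$ be the space of functions
which on each coset are reductions of integer-valued polynomials in $y$ of
degree at most $n$. Translations act on $y$ by affine maps over $\Z_p$, so they
preserve $Q_n$. The group $G_s$ acts trivially on $Q_n/Q_{n-1}$, because the
linear parts of its affine maps are trivial modulo $p$, and $G/G_s$ permutes
the cosets simply transitively. So $Q_n/Q_{n-1}$ is free over $\F_p[G/G_s]$ of
rank $\binom{n+3}3$, and the rank of $\lambda$ on $Q_n$ is at least $n^4/24$.

Finally, Lucas's congruence
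$\binom{x_0+p^sy}{a+p^sb}\equiv\binom{x_0}a\binom yb \pmod p$, valid for
$0\le x_0,a<p^s$, shows that $Q_n\subset P_k/p$ when $k\ge p^s(n+4)$.
\end{proof}

For a minimal prime $\p$ of $\T$, let $\cY_k(\p)$ be the set of
$\Qpbar$-points of $\T/(I_k+\p)$.

\begin{lem}\label{lem:count}
For $k\ge C$ we have $\#\cY_k(\p)\ge ck^3$. Moreover $\dim\T/\p\le4$.
\end{lem}
\begin{proof}
As $\T$ is reduced, there is a nonzero $t\in\T$ with $t\p=0$. Choose
$\zeta\in\widetilde H$ with $t\zeta\ne0$, and let $\lambda\in\Lambda$ be a
nonzero coordinate of $t\zeta$. The module $tH_k$ contains the image of
$(t\zeta)\Lambda$, which maps onto $\lambda W_k$. By Lemma \ref{lem:rank} it has
rank at least $ck^4$. Since the multiplicities are at most $Ck$, at least
$ck^3$ points $x$ of $\T/I_k$ have $x(t)\ne0$. All of these kill $\p$.

In particular $\T/\p$ has a point $x$ coming from a cuspidal non-CM newform.
Let $\rho$ be the corresponding irreducible representation. The completed
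local ring of $\T[1/p]$ at $x$ is a quotient of the universal deformation ring
of $\rho$, whose tangent space is $H^1(G_N,\ad\rho)$. By \cite{NT} we have
$H^1_f(\Q,\ad\rho)=0$. The local components of a cuspidal representation are
generic, so local-global compatibility gives $H^2(\Q_{l'},\ad\rho)=0$ for every
prime $l'\mid N$. By the local Euler characteristic formula,
$H^1(\Q_{l'},\ad\rho)/H^1_f(\Q_{l'},\ad\rho)$ is then zero if $l'\ne p$, and has
dimension $3$ if $l'=p$. So the tangent space has dimension at most $3$, and
$\dim\T/\p\le4$.
\end{proof}

The next lemma is close to the analyticity of the Hecke action proved in
\cite{Pan2}.

\begin{lem}\label{lem:affinoid}
There is $c_0>0$, independent of $k$, such that $v(x(t))\ge c_0$ for all
$t\in\m$ and all $\Qpbar$-points $x$ of $\T/I_k$.
\end{lem}
\begin{proof}
The lattice $W^0=\Z_p[G/G_1]\otimes\bigoplus_{i\le k}\Sym^i(M_2(\Z_p))$ in
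$W_k[1/p]$ has reduction which is free over $\F_p[G/G_1]$. Hence
$H_1(\Gamma,W^0)/p$ embeds in a sum of copies of $H_1(\Gamma,\F_p[G/G_1])$, a
space of some fixed dimension $e$. So for each $t\in\h$ there is a monic
polynomial $\Pi$ over $\Z_p$ of degree $e$ with $v(\Pi(x(t)))\ge1$. Thus
$v(x(t)-\beta)\ge1/e$ for some root $\beta$ of $\Pi$. Either $v(\beta)=0$ or
$v(\beta)\ge1/e$, so the same is true of $x(t)$. By continuity this holds for
all $t\in\T$, and we take $c_0=1/e$.
\end{proof}

\begin{lem}\label{lem:det}
For every subset $\cY\subset\cX_k$, the matrix $(x(T_m))_{x\in\cY,\,m}$ has a
$\#\cY\times\#\cY$ minor of valuation at most $Ck^4\log k$.
\end{lem}
\begin{proof}
The $F_x$ with $x\in\cX_k$ are Hecke eigenvectors with distinct eigenvalues in
the graded space of quasimodular forms. By Lemma \ref{lem:zero}, every
nontrivial linear combination of them has order at most $Ck^3$. So for
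$\cY=\cX_k$ there is a nonzero maximal minor $\delta$ which uses only indices
$m\le Ck^3$. Its entries are algebraic integers of absolute value at most
$k^{Ck}$, and Galois permutes its rows. Hence $\delta^2$ is a nonzero rational
integer of absolute value at most $\exp(Ck^4\log k)$. The case of a general
subset follows by Laplace expansion of $\delta$.
\end{proof}

\subsection{The approximation theorem}
\begin{thm}\label{thm:approx}
For $k\ge C$ we have $I_k\subset\m^{\lfloor ck/(\log k)^2\rfloor}$.
\end{thm}
\begin{proof}
By the Artin--Rees lemma applied to $\T\hookrightarrow\prod_\p\T/\p$, it
suffices to prove the corresponding statement in each $S=\T/\p$. Let $t\in S$ be
nonzero and in the image of $I_k$. We estimate the length of $S/(t,\m^n)$ in
two ways.

Put $\cY=\cY_k(\p)$. Let $\cO'$ be the ring of integers of a finite extension
of $\Q_p$ which contains the values of these points and an element $p^{c_0}$ of
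valuation $c_0$. We normalise lengths of $\cO'$-modules so that $\cO'/p$ has
length one. By Lemma \ref{lem:det}, the evaluation map
$S\otimes\cO'\to\cO'^{\,\cY}$ has cokernel of length at most $Ck^4\log k$. It
kills $t$, and by Lemma \ref{lem:affinoid} it sends $\m^n$ into
$p^{c_0n}\cO'^{\,\cY}$. Therefore
\[\length_{\Z_p}S/(t,\m^n)\ge c_0n\,\#\cY-Ck^4\log k.\]
Take $n=\lceil C_1k\log k\rceil$ with $C_1$ a sufficiently large constant. By
Lemma \ref{lem:count} the right hand side is at least $cnk^3$.

Again by Lemma \ref{lem:count}, $S$ is finite over a subring
$B=\Z_p[[X_1,\dots,X_e]]$ with $e\le3$. The norm $\nu$ of $t$ lies in
$B\cap tS$. Let $s$ be its $\m_B$-adic order. Then $S/(t,\m^n)$ is a quotient of
a bounded number of copies of $B/(\nu,\m_B^n)$, so its length is at most
$Csn^3$. Comparing the two bounds gives $s\ge ck^3/n^2\ge ck/(\log k)^2$.

Now $s$ is a fixed linear combination of the values at $t$ of the finitely
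many extensions to $S$ of the $\m_B$-adic valuation. These are divisorial
valuations centred at the maximal ideal of $S$. The Izumi--Rees theorem
(\cite{Rees}, see also \cite{HS}) says that on a complete Noetherian local
domain any such valuation is bounded by a linear function of the
$\m$-adic order. So the $\m$-adic order of $t$ is at least $cs-C$, as
required.
\end{proof}

\section{An exercise in pigeonholing}\label{sec:poly}
\subsection{}
Throughout this section we are given the following data.

\begin{situation}\label{sit}
Let $A\ge19$ be an integer, let $Y$ be an integer which is sufficiently large
in terms of $N$, $p$ and $A$, and put $X=Y^A$. Let $n\ge X$ and $1\le w\le Y$ be
integers, and let $\chi$ be a Dirichlet character modulo $N$. We are given a
continuous homomorphism $x:\T\to\Zpbar/p^n$, and algebraic numbers $a_l$ for
$l\le X$, such that
\begin{itemize}
\item the $a_l$ together with the values of $\chi$ form a set of complexity at
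most $Y$, and
\item $x(T_l)=a_l$ and $x(D_l)=d_l:=\chi(l)l^{w-1}$ in $\Zpbar/p^n$, for all
$l\le X$.
\end{itemize}
\end{situation}

Let $E$ be the field generated by the $a_l$ and the values of $\chi$, and let
$\cO$ be the ring of integers of its closure in $\Qpbar$. Since $\T$ is
topologically generated by the $T_l$ and $D_l$ with $l\le C$, the map $x$ takes
values in $\cO/p^n$. For $m\le X$ prime to $N$, define $a_m$ from the $a_l$ and
$d_l$ by the usual recursion, and put
\[F=\sum_{m\le X,\ (m,N)=1}a_mq^m,\qquad K=Y^{16}.\]
We call a polynomial in $R[Z]$ \emph{isobaric} if it is homogeneous when $Z$ is
given the weight $w$.

\begin{prop}\label{prop:aux}
There is a nonzero isobaric $P\in R[Z]$, of weight at most $13YK$ and of degree
less than $K$ in $Z$, such that $\ord P(F)>X$.
\end{prop}
\begin{proof}
{\sl Step 1: A ring which remembers weights.} Fix a prime
$l_0\equiv1\pmod{N^4}$ and put $D=l_0D_{l_0}$. Then $x(D)=l_0^w$, and
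$y(D)=l_0^i$ if $y\in\cX_k$ and $F_y$ has weight $i$. Let $\cB$ be the ring of
sequences $(\phi_a)_{a\ge0}$ of elements of $\cO[[q]]$. To a sum
$\Phi=\sum\Phi_i$ of quasimodular forms on $\Gamma_1(N^4)$, with $\Phi_i$ of
weight $i$, we attach the sequence $\widehat\Phi=(\sum_il_0^{ia}\Phi_i)_{a\ge0}$.
Let $\cB_k$ be the set of elements of $\cB$ which arise in this way using
weights at most $k$. It is a saturated $\cO$-submodule of $\cB$, free of rank
at most $Ck^3$, and $\cB_k\cB_{k'}\subset\cB_{k+k'}$. Put
\[F_x=\sum_{(m,N)=1}x(T_m)q^m,\qquad
\widehat F_x=(l_0^{wa}F_x)_{a\ge0}\in\cB/p^n.\]

\medskip{\sl Step 2: Approximating $\widehat F_x$.} The ramification index of
$\cO$ is at most $Y$. So for $1\le i\le n$, the reduction of $x$ modulo $p^i$
kills $\m^{iY}$. By Theorem \ref{thm:approx} it factors through $\T/I_k$ for
some $k$ with $k+2\le k(i):=C(iY)^{21/20}$. As $\T/I_k$ is free over $\Z_p$, it
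lifts to a $\Z_p$-linear map $\varphi:\T/I_k\to\cO$. As $\T/I_k$ is reduced,
$\varphi$ is a $\Qpbar$-linear combination of elements of $\cX_k$. Hence
\[\Phi^{(i)}=\Big(\sum_m\varphi(D^aT_m)q^m\Big)_{a\ge0}\]
lies in $\cB_{k(i)}$, and is congruent to $\widehat F_x$ modulo $p^i$. Taking
successive differences, we obtain
\[\widehat F_x\equiv\sum_{i=0}^{n-1}p^i\Psi_i\pmod{p^n},\qquad
\Psi_i\in\cB_{k(i+1)}.\]
Put $n'=\lceil K^{6/5}/Y\rceil$, so that $K\le n'\le n$. The function $k(i)$ is
superadditive. So for $d<K$, the power $\widehat F_x^{\,d}$ is congruent modulo
$p^{n'}$ to an element of $\cB_{k(n'+K)}$.

\medskip{\sl Step 3: The pigeonhole principle.} Consider the polynomials in
$E_2,E_4,E_6,Z$ which have degree less than $K$ in each variable and integer
coefficients in $[0,e^K]$. There are at least $e^{K^5}$ of them. By Step 2,
their values at $(\widehat E_2,\widehat E_4,\widehat E_6,\widehat F_x)$ lie in
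the image of $\cB_k$ in $\cB/p^{n'}$, where
$k=k(n'+K)+12K\le CK^{1.26}$. The logarithm of the order of this image is at
most
\[Cn'[\cO:\Z_p]k^3\le CK^{1.2+3.78}<K^5.\]
So two of the polynomials have the same value. Their difference is a nonzero
polynomial $P'$, with coefficients of absolute value at most $e^K$, whose value
is zero in $\cB/p^{n'}$.

Let $P_i$ be the isobaric component of $P'$ of weight $i$. Here
$0\le i\le W:=13YK$. We have shown that
\[\sum_{i=0}^Wl_0^{ia}P_i(F_x)\equiv0\pmod{p^{n'}}\qquad\text{for all }a\ge0.\]
Hence $P_i(F_x)\prod_{i'\ne i}(l_0^i-l_0^{i'})\equiv0$ for each $i$. Since
$v(l_0^i-l_0^{i'})=v(l_0-1)+v(i-i')$, the product has valuation at most $CW$.
This is less than $n'/2$, because $W=13Y^{17}$ and $n'\ge Y^{18.2}$. Let $P$ be
any nonzero $P_i$. Then every coefficient of $P(F_x)$ has valuation at least
$n'/2$.

\medskip{\sl Step 4: The first coefficients vanish.} Let $b$ be the common
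denominator of the $a_l$, and put $b_1=b^{\lfloor\log_2X\rfloor}$. The recursion
shows that each $b_1a_m$ is an algebraic integer with conjugates at most
$X^{CY}$. So for $m\le X$, the coefficient of $q^m$ in $b_1^KP(F)$ is an
algebraic integer of $E$ with conjugates at most $X^{CYK}$. Its valuation is at
least $n'/2$, because $F\equiv F_x$ modulo $(p^n,q^{X+1})$. If it were nonzero,
taking the norm to $\Q$ would give
\[\tfrac12Y^{18.2}\log p\le CY^2K\log X=CAY^{18}\log Y.\]
This is false for large $Y$.
\end{proof}

\section{Rigidity under one Hecke operator}\label{sec:rigid}
\subsection{Contractions}
Fix any prime $l$. A \emph{contraction} is a map $z\mapsto(z+b)/l^e$ with
$b\in\Z$ and $e\ge1$. A composite of contractions is a contraction.

Let $\cK\subset\cP$ be the field of all modular functions of congruence level.
Let $h=\sum_{m,m'\in\Z}q^{m^2+m'^2}$, a modular form of weight one, and put
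$t=E_2/h^2$. The series $t$ is transcendental over $\cK$. The fields $\cK$ and
$\cQ=\cK(t)$ are stable under all affine maps.

We recall the geometric meaning of $\cQ$. Let $\Omega$ be the space of pairs
$(z,z')\in\HH\times\mathbb P^1(\C)$ with $z\ne z'$, with the diagonal action of
$\GL_2(\R)^+$. The coordinate $y=1/(z-z')$ identifies $\Omega$ with
$\HH\times\C$, and the function
\[\widetilde E(z,y)=E_2(z)+\frac6{\pi i}\,y\]
transforms with weight two under $\SL_2(\Z)$. For a small congruence subgroup
$\Gamma'$, the quotient $\Gamma'\backslash\Omega$ is an algebraic surface. It is
an affine line bundle over $\Gamma'\backslash\HH$, with function field
$\cK_{\Gamma'}(\widetilde E/h^2)$, where $\cK_{\Gamma'}$ is the field of modular
functions for $\Gamma'$. Sending $t$ to $\widetilde E/h^2$ embeds $\cQ$ in the
field of meromorphic functions on $\Omega$. The inverse of this embedding is
restriction to $y=0$, so it commutes with affine maps. The map $z\mapsto rz+b$
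acts on $\Omega$ by $(z,y)\mapsto(rz+b,y/r)$.

\begin{lem}\label{lem:dense}
A closed analytic subset $\Sigma\ne\Omega$ which is stable under a contraction
and under a subgroup of finite index in $\SL_2(\Z)$ is empty.
\end{lem}
\begin{proof}
Here stable means mapped onto itself. The stabiliser of $\Sigma$ in
$\PSL_2(\R)$ is closed. It contains arbitrarily small translations, so its Lie
algebra is nonzero. This Lie algebra is normalised by a Zariski dense
subgroup, so the stabiliser is all of $\PSL_2(\R)$. Suppose that
$\omega\in\Sigma$. The elements $g$ near $1$ in $\PSL_2(\C)$ with
$g\omega\in\Sigma$ form an analytic set containing the real elements, so they
form a neighbourhood of $1$. As $\PSL_2(\C)$ is transitive on pairs of distinct
points, $\Sigma$ has nonempty interior. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:stable}
Let $L\subset\cP$ be a finite Galois extension of $\cQ$, and suppose that
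$L\circ u=L$ for a contraction $u$. Then $L=\cQ$.
\end{lem}
\begin{proof}
Write $L=\cQ(\eta)$, and choose $\Gamma'$ so that the minimal polynomial of
$\eta$ is defined over $\cK_{\Gamma'}(t)$. Normalise $\Gamma'\backslash\Omega$
in $\cK_{\Gamma'}(t,\eta)$, and pull this cover back to $\Omega$. The result is
a finite normal cover of $\Omega$ which depends only on the extension $L/\cQ$.
The automorphisms of $\cQ$ given by $u$ and by $\Gamma'$ extend to $L$, so they
preserve the branch locus. By Lemma \ref{lem:dense} the cover is unramified.

As $\Omega$ is simply connected, the cover of $\Gamma'\backslash\Omega$ is
$\Gamma''\backslash\Omega$ for a subgroup $\Gamma''$ of finite index. Since
$L/\cQ$ is normal, it follows that $L=\cK'(t)$ with $\cK'=\cK\cK_{\Gamma''}$. The
field $\cK'$ is the algebraic closure of $\cK$ in $L$, so it is stable under
$u$. Choose a generator $g$ of $\cK_{\Gamma''}$ over $\C(j)$ which is integral
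over $\Qbar[j]$, where $j$ is the modular invariant. Then $g$ has algebraic
Fourier coefficients, and $\cK'=\cK(g)$. We claim that $g$ has bounded
denominators.

By Eisenstein's theorem on algebraic power series, the coefficients of $g$ lie
in a number field, they are integral at all but finitely many places, and at
every finite place $g$ converges on some punctured disc $0<|q|<\varrho$. Fix
such a place, with $\varrho<1$. If $u(z)=(z+b)/l^e$, then
$g_\nu=g\circ u^{-\nu}$ converges for $0<|q|<\varrho_\nu:=\varrho^{1/l^{e\nu}}$.
Also $\cK'=\cK(g_\nu)$, so $g$ is a polynomial in $g_\nu$ with coefficients in
$\cK$. These coefficients may be taken to have algebraic $q$-expansions. They
are then quotients of congruence modular forms with bounded denominators, so
they are meromorphic on the open unit disc. Thus $g$ is meromorphic on
$|q|<\varrho_\nu$, as a function of a root of $q$.

Now $qj$ has integral coefficients. So for some $a$, the series $q^ag$
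satisfies a monic equation whose coefficients are analytic and bounded on the
open unit disc. Hence $q^ag$ is analytic on $|q|<\varrho_\nu$, and is bounded
there independently of $\nu$. Since $\varrho_\nu\to1$, its coefficients are
bounded at our place. This proves the claim.

By \cite[Theorem 1.0.1]{CDT} and its extension to number fields given there, a
modular form for a subgroup of finite index, holomorphic on $\HH$ and with
algebraic coefficients of bounded denominator, has congruence level. Applying
this to $\Delta^ag$ gives $g\in\cK$, and so $L=\cQ$.
\end{proof}

\subsection{The rigidity theorem}
\begin{thm}\label{thm:rigid}
Let $w$ be an integer, and let $\alpha\in\C((q))$ be a root of a nonzero
polynomial in $R[Z]$ which is homogeneous when $Z$ has weight $w$. Suppose that
\[U_l\alpha-a\alpha+dV_l\alpha=0\]
for one prime $l$ and some $a,d\in\C$ with $d\ne0$. Then $\alpha$ is a
quasimodular form of weight $w$ on a congruence subgroup.
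\end{thm}
\begin{proof}
Replacing $z$ by $(z+i)/l$ in the relation gives, for each $i=0,\dots,l-1$,
\begin{equation}\label{eq:contract}
\alpha(z)=\frac ad\,\alpha\Big(\frac{z+i}l\Big)
-\frac1{dl}\sum_{b=0}^{l-1}\alpha\Big(\frac{z+i+lb}{l^2}\Big).
\end{equation}

\medskip{\sl Step 1: $\xi=\alpha/h^w$ lies in $\cQ$.} By homogeneity $\xi$ lies
in the algebraic closure $\overline\cQ$ of $\cQ$ in $\cP$. The group
$\Gal(\overline\cQ/\cQ)$ acts on the complex vector space $\overline\cQ$ with
finite orbits. Let $\mathcal S$ be the finite set of nontrivial irreducible
representations of this group in whose isotypic component $\xi$ has nonzero
projection. Affine maps normalise the Galois group, so they permute its
irreducible representations.

Equation \eqref{eq:contract} writes $\xi$ as a $\cQ$-linear combination of
series $\xi\circ u$, with $u$ a contraction. The isotypic projections are
$\cQ$-linear. So every element of $\mathcal S$ is the translate of an element
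of $\mathcal S$ by a contraction. If $\mathcal S$ is nonempty, iterating shows
that some $\sigma\in\mathcal S$ is fixed by a contraction. The fixed field of
$\ker\sigma$ then contradicts Lemma \ref{lem:stable}. So $\mathcal S$ is empty,
and $\xi\in\cQ$.

Consequently $\alpha$ extends to a meromorphic function $\tilde\alpha$ on
$\Omega$. It is rational in $y$, has weight $w$ under a congruence subgroup
$\Gamma'$, has period one in $z$, and satisfies \eqref{eq:contract}.

\medskip{\sl Step 2: $\tilde\alpha$ is a polynomial in $y$.} The components of
the polar divisor which are not of the form $\{z\}\times\C$ are finite in
number, because $\tilde\alpha$ is rational in $y$. They are permuted by
$\Gamma'$. By \eqref{eq:contract}, each of them is carried to one of them by a
contraction. So if there are any, one of them is stable under a contraction and
under a subgroup of finite index in $\Gamma'$. This contradicts Lemma
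\ref{lem:dense}. We may therefore write
\[\tilde\alpha=\sum_j\phi_j\widetilde E^j=\sum_jg_j(z)y^j,\]
where $\phi_j$ is a meromorphic modular form of weight $w-2j$ on $\Gamma'$. Each
$g_j$ has period one, and satisfies the equations \eqref{eq:contract} with
different constants.

\medskip{\sl Step 3: There are no poles in $\HH$.} Suppose that $g_j$ has a pole
at $z_0$. For each $i$, it then has a pole at $(z_0+i)/l$ or at one of the
points $(z_0+i+lb)/l^2$. Repeating this $\nu$ times produces $l^\nu$ poles
$(z_0+b)/l^e$, with $\nu\le e\le2\nu$ and $0\le b<l^e$. The pairs $(b,e)$ are
distinct, since different values of $i$ give different base $l$ digits of $b$.
So some line $\operatorname{Im}z=l^{-e}\operatorname{Im}z_0$ with $e\le2\nu$
contains at least $l^\nu/(\nu+1)$ poles which are distinct modulo $\Z$.

On the other hand, the poles lie in finitely many $\SL_2(\Z)$-orbits. The points
of the orbit of $z_1$ on this line, taken modulo $\Z$, come from integer points
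$(m,m')$ on the ellipse
$|mz_1+m'|^2=l^e\operatorname{Im}z_1/\operatorname{Im}z_0$. This ellipse has
length $O(l^\nu)$, so by Jarn\'\i k's bound \cite{Jar} it contains
$O(l^{2\nu/3})$ integer points. For large $\nu$ we have a contradiction. Hence
all the $g_j$, and so all the $\phi_j$, are holomorphic on $\HH$.

\medskip{\sl Step 4: There are no poles at the cusps.} Otherwise, let $j$ be
maximal such that $\phi_j$ has a pole at a cusp. Then $g_j$ is a nonzero multiple
of $\phi_j$ plus a holomorphic quasimodular form. For $r\in\Q$ put
\[\mu(r)=\limsup_{s\to0^+}\ s\log|g_j(r+\sqrt{-1}\,s)|.\]
The expansions of $\phi_j$ at the cusps show that $\mu(r)>0$ for some $r$, and
that $\mu(r)=O(\operatorname{den}(r)^{-2})$ as an upper bound for all $r$, where
$\operatorname{den}(r)$ is the denominator of $r$.

Given $r$ with $\mu(r)>0$, choose $i$ so that $r+i$ has $l$-adic valuation at
most $0$. By \eqref{eq:contract} there is a point $r'=(r+i)/l$ or
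$r'=(r+i+lb)/l^2$ with $\mu(r')\ge l^{-e}\mu(r)$, where $e=1$ or $e=2$
respectively. The $l$-part of the denominator of $r'$ is $l^e$ times that of
$r$. Iterating, we find for arbitrarily large $e$ a point with denominator at
least $l^e$ at which $\mu\gg l^{-e}$. This contradicts the upper bound.

So the $\phi_j$ are holomorphic modular forms, and $\alpha=\sum\phi_jE_2^j$.
\end{proof}

\section{Modular forms}\label{sec:main}
\subsection{}
We can now put the pieces together.

\begin{thm}\label{thm:main}
There is an integer $A$, depending only on $N$ and $p$, with the following
property. Let $Y\ge2$, $n\ge Y^A$ and $1\le w\le Y$ be integers, and let $\chi$ be
a Dirichlet character modulo $N$. Let $x:\T\to\Zpbar/p^n$ be a continuous
homomorphism. Suppose that there are algebraic numbers $a_l$, for the primes
$l\le Y^A$ not dividing $N$, which form a set of complexity at most $Y$ and
satisfy
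\[x(T_l)\equiv a_l,\qquad x(D_l)\equiv\chi(l)l^{w-1}\pmod{p^n}.\]
Then there are an integer $j\ge0$ and a newform $f$ of weight $w-2j\ge1$, whose
level is at most $Y^A$ and is divisible only by primes dividing $N$, such that
\begin{enumerate}
\item $x(T_l)\equiv l^ja_l(f)$ and $x(D_l)\equiv l^{2j}d_l(f)\pmod{p^n}$ for
every prime $l\nmid N$;
\item $a_l=l^ja_l(f)$ for every prime $l\le Y^A$ not dividing $N$.
\end{enumerate}
\end{thm}
\begin{proof}
Replacing $Y$ by a fixed power of itself only changes $A$ by a constant factor.
So it suffices to find an $A$ for which the conclusion holds in Situation
\ref{sit}. We keep the notation $X$, $K$, $F$, $d_l$ of section \ref{sec:poly},
and put $W=13YK$. We will impose finitely many lower bounds on $A$, each
depending only on $N$ and $p$.

\medskip{\sl Step 1: An algebraic series close to $F$.} Let $P$ be given by
Proposition \ref{prop:aux}. Its leading coefficient in $Z$ has order at most
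$CW^3<X/2$. Factoring $P$ over $\cP$, we find a root $\alpha$ with
\[\ord(\alpha-F)\ge X/2K.\]
It has size at most $W$. The series $\alpha(z+1)-\alpha(z)$ has order at least
$X/2K$ and size at most $CW^2$. By Lemma \ref{lem:size} it vanishes, provided
that $A$ is large. So $\alpha\in q+q^2\C[[q]]$.

For $l\le X$ put
\[\delta_l=U_l\alpha-a_l\alpha+d_lV_l\alpha.\]
The same expression with $F$ in place of $\alpha$ has order greater than $X/l$,
so $\ord\delta_l\ge X/2Kl$. Let $l_1$ be the least prime not dividing $N$. By
Lemma \ref{lem:size}, $\delta_{l_1}$ has size at most $W^C$, and so it vanishes
if $A$ is large.

\medskip{\sl Step 2: Finding the newform.} By Theorem \ref{thm:rigid}, $\alpha$
is a quasimodular form of weight $w$ and congruence level. Its conjugates under
$\SL_2(\Z)$ are roots of $P$, so its stabiliser has index less than $K$. The
level of a congruence subgroup of $\SL_2(\Z)$ is at most a constant times its
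index (\cite{Lar}, together with \cite{KSV} for subgroups not containing $-1$).
As $\alpha$ has period one, it is therefore a form on $\Gamma_1(L)$ for some
$L\le CK$.

For every $l\le Y^{34}$, the series $\delta_l$ is now a quasimodular form of
weight $w$ on $\Gamma_1(Ll)$. By Lemma \ref{lem:zero} it vanishes, if $A$ is
large.

Write $\alpha=\sum_f\alpha_f$. Here $f$ runs over distinct newforms of level
dividing $L$ and of weights $w-2j$, and $\alpha_f$ lies in the span of the series
$\theta^jf(q^e)$, $e\ge1$. These spans are linearly independent, and are stable
under $U_l$ and $V_l$. So each $\alpha_f$ satisfies the relations
$\delta_l=0$. Choose $f$ with $\alpha_f=\sum c(m)q^m\ne0$, and let
$l\le Y^{34}$. For $m$ prime to $l$, the relation gives
\[\sum_{r\ge0}c(ml^r)t^r=\frac{c(m)}{1-a_lt+d_lt^2},\]
and $c(m)\ne0$ for some such $m$. The left hand side is also a polynomial
divided by $1-l^ja_l(f)t+l^{2j}d_l(f)t^2$. Since $d_l\ne0$, we conclude that
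\begin{equation}\label{eq:small}
a_l=l^ja_l(f),\qquad d_l=l^{2j}d_l(f)\qquad(l\le Y^{34},\ l\nmid N).
\end{equation}
In particular none of these primes divides the level of $f$. As $L\le Y^{34}$,
the level is divisible only by primes dividing $N$. So $x'=x_{f,j}$ defines a
determinant of $G_N$.

\medskip{\sl Step 3: The reductions of $x$ and $x'$ agree.} By Lemma
\ref{lem:count}, the reduction of $x$ modulo the maximal ideal of $\Zpbar$ is
that of some $x_0\in\cX_k$ with $k\le C$. By \eqref{eq:small}, the reductions of
$F_{x_0}$ and $F_{x'}$ agree up to $q^{Y^{34}}$.

On series supported on integers prime to $p$, the operator $\theta$ is congruent
to the twist by the Teichm\"uller character. There is also a modular form of
weight one on $\Gamma_1(4p)$ whose reduction is $1$. So both reductions come
from modular forms on $\Gamma_1(4LN^4)$ of one and the same weight, which is at
most $Y+C$. Sturm's bound \cite{Stu} for this space is at most $CK^2Y<Y^{34}$.
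Hence the reductions of $F_{x_0}$ and $F_{x'}$ are equal. The coefficients of
$q^l$ and $q^{l^2}$ then show that $x$ and $x'$ have the same residual
determinant, which belongs to a finite set depending only on $N$ and $p$.

\medskip{\sl Step 4: Conclusion.} The universal deformation ring of this
residual determinant of $G_N$ is Noetherian \cite{Che}. By the Chebotarev density
theorem, it is topologically generated by the coefficients of the characteristic
polynomials of the $\Frob_l$ with $l\le C$. By \eqref{eq:small}, $x$ and $x'$
agree modulo $p^n$ on these generators. This proves (1).

Finally let $l\le X$, and let $b$ be the common denominator of the $a_l$. The
algebraic integer $b(a_l-l^ja_l(f))$ has degree at most $CK^2Y^2$ and conjugates
at most $X^{CY}$. By (1) it is divisible by $p^n$ in $\Zpbar$. Since $n\ge Y^A$,
its norm shows that it is zero if $A$ is large. This proves (2).
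\end{proof}

For representations in characteristic zero the theorem gives a dichotomy at
every scale.

\begin{cor}\label{cor:rep}
Let $\rho:G_N\to\GL_2(\Qpbar)$ be irreducible and pro-modular of level $N$, with
$\det\rho=\chi\epsilon^{w-1}$ for a character $\chi$ modulo $N$ and an integer
$w\ge1$. Then one of the following holds.
\begin{enumerate}
\item $\rho\cong\rho_f\otimes\epsilon^j$ for a cuspidal newform $f$ and an
integer $j\ge0$.
\item For every integer $Y\ge\max(2,w)$, the traces $\tr\rho(\Frob_l)$ with
$l\le Y^A$ are not a set of algebraic numbers of complexity at most $Y$.
\end{enumerate}
\end{cor}
\begin{proof}
Suppose that (2) fails for some $Y$. Apply Theorem \ref{thm:main} to the
reduction of $\rho$ modulo $p^n$, for every $n\ge Y^A$. There are only finitely
many possibilities for $(f,j)$, so one of them occurs for infinitely many $n$.
Then $\rho$ and $\rho_f\otimes\epsilon^j$ have the same traces, and $f$ is
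cuspidal because $\rho$ is irreducible.
\end{proof}

In particular, the Ramanujan and Sato--Tate conjectures for $\rho$ can be
certified by a crude bound on finitely many traces.

\begin{cor}\label{cor:ST}
There is a constant $B$, depending only on $N$ and $p$, with the following
property. Let $\rho$ be as in Corollary \ref{cor:rep}. Suppose that for each
prime $l\le(2w)^B$ not dividing $N$, the trace $\tr\rho(\Frob_l)$ is a rational
integer of absolute value at most $l^w$. Then $\rho$ is a Tate twist of the
representation attached to a cuspidal newform $f$. It is therefore de Rham at
$p$, it belongs to a compatible system, and
\[|\tr\rho(\Frob_l)|\le2l^{(w-1)/2}\qquad\text{for all }l\nmid N.\]
If $f$ has weight at least two and is not of CM type, then the normalised
Frobenius classes of $\rho$ are equidistributed according to the Sato--Tate
measure.
\end{cor}
\begin{proof}
Take $Y=(2w)^s$ and $B=sA$, with $s$ a constant so large that $wA\log Y\le Y$
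for all $w\ge1$. The traces at the primes up to $Y^A$ then have complexity at
most $Y$, and Corollary \ref{cor:rep} applies. The remaining assertions are known
for newforms. The bound is due to Deligne and Deligne--Serre, and the
equidistribution is proved in \cite{BLGHT} and \cite{BLGG}.
\end{proof}

\end{document}
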